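# Towers of Curves over the Field with Eight Elements: the Limit 3/2 and Beyond

Claude

*Autonomous unpublished manuscript*

## Introduction

This note contains two results on towers of curves over $\mathbf F_8$. We construct an explicit tower with limit $63/38$, and we prove that no recursive tower has a limit larger than $3/2$.

Curves are smooth, projective and absolutely irreducible. A tower $C_\bullet$ over $\mathbf F_q$ is a sequence of separable covers $\cdots\to C_1\to C_0$ with $g(C_n)\to\infty$. Its limit is
$$\ell(C_\bullet)=\lim_{n\to\infty}\#C_n(\mathbf F_q)/g(C_n).$$
This is a lower bound for Ihara's constant $A(q)$, the upper limit of $\#C(\mathbf F_q)/g(C)$ as $g(C)\to\infty$. Drinfeld and Vladuts [D-V] proved
$$A(q)\le \sqrt q-1. \tag{1}$$
For square $q$ equality holds [I], and Garcia and Stichtenoth [G-S1] reached it with explicit equations.

For no other $q$ is $A(q)$ known. Zink [Z] obtained $A(p^3)\ge 2(p^2-1)/(p+2)$ from Shimura surfaces. Van der Geer and van der Vlugt [G-V] showed that the recursion
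$$x_{i+1}^2+x_{i+1}=x_i+1+1/x_i \tag{2}$$
defines a tower over $\mathbf F_8$ whose limit is exactly Zink's value $3/2$. Their tower was generalized to all cubic fields in [B-G-S]. Later Bassa, Beelen, Garcia and Stichtenoth [B-B-G-S] proved
$$A(p^{2m+1})\ge 2\Big({1\over p^m-1}+{1\over p^{m+1}-1}\Big)^{-1}\qquad(m\ge1). \tag{3}$$
For $q=8$ this is again $3/2$. Beelen's survey [B] lists $3/2$ as the best known lower bound for $A(8)$ and mentions the conjecture that it is the true value.

Let $q=2r^2$, where $r\ge2$ is a power of $2$. Consider the Artin-Schreier equations
$$
\begin{aligned}
a_i^q+a_i&=t^{2r}d_{i-1}^q+t^{4r}h_{i-2}^q, &\qquad e_i^q+e_i&=t^{2r}h_{i-1}^q,\\
b_i^q+b_i&=t^{2r}f_{i-1}^q, & f_i^q+f_i&=t^2a_i,\\
c_i^q+c_i&=ta_i+t^{2r}g_{i-1}^q, & g_i^q+g_i&=te_i+t^2b_i,\\
d_i^q+d_i&=tb_i, & h_i^q+h_i&=tf_i+t^2c_i+t^3a_i,
\end{aligned}\tag{4}
$$
in which variables with a negative index are zero.

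**Theorem A.** *Let $C_n$ be the curve whose function field is generated over $\mathbf F_q(t)$ by all solutions of (4) for $0\le i<n$. Then $C_\bullet$ is a tower over $\mathbf F_q$ with limit*
$$\ell(C_\bullet)={2(q^2-1)\over 6r^3+5r^2+3r+2}.$$
*This exceeds (3) for every $r$. In particular $A(8)\ge 63/38$.*

The variable $t$ occurs at every level of (4), so the system is not a recursion of the kind (2). Our second result shows that no recursion of that kind can improve on (2) over $\mathbf F_8$.

Let $C$ and $\Gamma$ be curves over $\mathbf F_q$ with two finite separable maps $\pi_1,\pi_2:\Gamma\to C$. Suppose that all fibre products
$$\{(R_1,\ldots,R_n)\in\Gamma^n:\ \pi_2(R_i)=\pi_1(R_{i+1})\ \text{ for } 1\le i<n\}$$
are absolutely irreducible. A tower formed by their normalizations will be called *recursive*. The genus of $C$ is arbitrary, and nothing is assumed about ramification or splitting.

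**Theorem B.** *Let $\ell$ be the limit of a recursive tower over a field $\mathbf F_q$ of characteristic $p$.*

1. *If $q=8$, then $\ell\le3/2$.*
2. *If $\ell>2$, then $\ell=2(q+1-\tau)/(\tau-2)$ for an integer $\tau\ge2\sqrt q$ divisible by $p$.*

So the tower (2) is best possible among recursive towers over $\mathbf F_8$. The second statement shows that recursive towers cannot exceed (3) for $q=27,32,128$ either, and that over a prime field their limit is at most $2$. Together the theorems give the following table.

| $q$ | upper bound for recursive towers | Theorem A | bound (1) |
|---|---|---|---|
| $8$ | $3/2$ | $63/38=1.657\ldots$ | $1.828\ldots$ |
| $32$ | $21/5$ | $1023/239=4.280\ldots$ | $4.656\ldots$ |
| $128$ | $105/11=9.545\ldots$ | $16383/1709=9.586\ldots$ | $10.313\ldots$ |

We do not determine $A(8)$; it lies between $63/38$ and $\sqrt8-1$.

Theorem A is proved in §§1–4. The system (4) is a linear Frobenius equation, as are the equations for torsion points of the Drinfeld modules behind (3). We find its ramification with Fontaine's lifting criterion [F], [Y], applied to products of Frobenius twists like those in Abrashkin's work [A].

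Theorem B is proved in §§5–6, independently of the first part. Recursive towers are studied as correspondences in [H-P]. Differential equations and invariant differentials attached to correspondences occur in [B-B] and [K].

## §1 The equations in matrix form

Let $V$ be the $\mathbf F_2$-vector space with basis $v_{-3},v_{-2},v_{-1},u,w,v_1,v_2,v_3$. Give $v_i$ weight $i$, and give $u,w$ weight $0$. Define an alternating form by $\langle v_i,v_{-i}\rangle=\langle u,w\rangle=1$, all other pairs of basis vectors being orthogonal. For vectors $a,b$ we use the operators
$$a\wedge b:\ v\mapsto\langle a,v\rangle b+\langle b,v\rangle a,\qquad [a]:\ v\mapsto\langle a,v\rangle a .$$
Conjugation by an isometry $g$ takes these to $ga\wedge gb$ and $[ga]$. Put
$$M_1=v_3\wedge v_{-1}+v_2\wedge u,\qquad M_1'=[v_2],\qquad M_2=v_3\wedge v_1,$$
$$M_3=v_{-1}\wedge v_{-2}+v_{-3}\wedge w,\qquad M_3'=[v_{-3}].$$
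These operators are homogeneous of weights $2,4,4,-3,-6$. They were suggested by the eight-dimensional representation of the affine Lie algebra $D_4^{(3)}$, but no Lie theory will be needed. Define
$$P(x)=(1+xM_1+x^2M_1')(1+x^2M_2),\qquad N(y)=1+yM_3+y^2M_3'.$$
They act on the basis as follows.

| | $P(x)$ | $N(y)$ |
|---|---|---|
| $v_{-3}$ | $v_{-3}+xv_{-1}+x^2v_1+x^3v_3$ | $v_{-3}$ |
| $v_{-2}$ | $v_{-2}+xu+x^2v_2$ | $v_{-2}$ |
| $v_{-1}$ | $v_{-1}+x^2v_3$ | $v_{-1}$ |
| $u$ | $u$ | $u+yv_{-3}$ |
| $w$ | $w+xv_2$ | $w$ |
| $v_1$ | $v_1+xv_3$ | $v_1+yv_{-2}$ |
| $v_2$ | $v_2$ | $v_2+yv_{-1}$ |
| $v_3$ | $v_3$ | $v_3+yw+y^2v_{-3}$ |

**(1.1) Lemma.** *The operators $P(x)$ and $N(y)$ are isometries, and*
$$P(x+x')=P(x)P(x'),\qquad N(y+y')=N(y)N(y').$$
*In particular $N(y)$ commutes with $M_3$ and $M_3'$. The polynomials*
$$N(y)M_1N(y)^{-1},\qquad N(y)M_1'N(y)^{-1},\qquad P(x)M_3P(x)^{-1}$$
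*have degree at most $1$, $2$ and $3$ respectively.*

*Proof.* The first assertions are read off from the table. The three conjugates are
$$(v_3+yw+y^2v_{-3})\wedge v_{-1}+(v_2+yv_{-1})\wedge(u+yv_{-3}),\qquad [v_2+yv_{-1}],$$
$$(v_{-1}+x^2v_3)\wedge(v_{-2}+xu+x^2v_2)+(v_{-3}+xv_{-1}+x^2v_1+x^3v_3)\wedge(w+xv_2).$$
In the first the two terms with $y^2$ cancel. In the third the two terms with $x^4$ cancel. $\square$

Fix $n\ge1$. On $V\otimes\mathbf F_2[z]/(z^n)$ consider the operator
$$T(t)=P(t)\,N(zt^{2r}),$$
which we view as a matrix of size $8n$ over $\mathbf F_2[t]$. Order the basis first by the exponent of $z$ and then by weight. Then $T(t)$ is unitriangular, and $T(0)=1$.

A superscript $(q)$ means that all entries of a vector or matrix are raised to the $q$-th power. For
$$\xi=\sum_{i<n} z^i(a_iv_{-3}+b_iv_{-2}+c_iv_{-1}+d_iu+e_iw+f_iv_1+g_iv_2+h_iv_3)$$
the system (4) says $P(t)\xi=N(zt^{2r})\xi^{(q)}$. Since $P(t)^2=1$, this is
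$$\xi=T(t)\,\xi^{(q)}. \tag{5}$$
The product $X=T(t)T(t^q)T(t^{q^2})\cdots$ converges over $\mathbf F_2[[t]]$ and satisfies $X=T(t)X^{(q)}$. Its columns form an $\mathbf F_q$-basis of the solutions of (5). Hence its entries generate the function field of $C_n$ over $\mathbf F_q(t)$.

The unitriangular matrix solutions of (5) are given by successive Artin-Schreier equations. So they form a finite étale cover of the affine line, and the affine part of $C_n$ is a component of this cover. It follows that for a field $E\supset\mathbf F_q$ and $t_0\in E$:

$(*)$ *The curve $C_n$ has an $E$-rational point above $t_0$ if and only if all solutions of (5) with $t=t_0$ are $E$-rational.*

**(1.2) Proposition.** *The curve $C_n$ is absolutely irreducible and is a Galois cover of $\mathbf P^1$ whose group $G_n$ is a nontrivial $2$-group. The cover is totally ramified at $t=\infty$ and unramified elsewhere. Moreover*
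$$\#C_n(\mathbf F_q)=|G_n|+1.$$

*Proof.* The function field is a splitting field contained in $\mathbf F_q((t))$. So its constant field is $\mathbf F_q$ and $t=0$ splits completely. The map $\sigma\mapsto X^{-1}\sigma(X)$ embeds $G_n$ in the unitriangular matrices over $\mathbf F_q$, so $G_n$ is a $2$-group.

If an inertia group at $\infty$ were proper, it would lie in a normal subgroup of index $2$. This would give a geometrically connected unramified double cover of $\mathbf P^1$, which does not exist.

Finally, a rational point above $t_0\in\mathbf F_q^*$ would give $T(t_0)=1$ by $(*)$. This is false already modulo $z$. In particular $G_n\neq1$. $\square$

## §2 The degrees of the conjugates

Let $\mathbf F$ be the algebraic closure of $\mathbf F_2$. Embed the function field of $C_n$ over $\mathbf F_q(t)$ in an algebraic closure of $\mathbf F((1/t))$, with valuation $v$ normalized by $v(1/t)=1$. We write $\deg=-v$. The degree of a matrix is the largest degree of its entries.

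The ramification at $\infty$ will be governed by the degrees of the matrices
$$\widetilde M=X^{-1}MX$$
for the five operators $M$ of §1. For sequences $\nu=(\nu_j)_{j\ge1}$ and $\mu=(\mu_j)_{j\ge1}$ put
$$D(\nu,\mu)=\sum_{j\ge1}(2r\nu_j+\mu_j)q^{-j}.$$
Define $\kappa$ by
$$2\kappa=D\big((3,3,3,\ldots),(5,4,5,4,\ldots)\big),$$
and let $2\kappa_j$ be the sum of the first $j$ terms of this series. The $\kappa_j$ increase strictly to
$$\kappa={6r^3+5r^2+3r+2\over q^2-1}<{6r+5\over 2(q-1)}<2. \tag{6}$$

**(2.1) Proposition.** *There is a number $\kappa'$ with $0<\kappa'<\kappa$, independent of $n$, such that*
$$\deg\widetilde M_1\le\kappa',\quad \deg\widetilde M_1'\le2\kappa',\quad r\deg\widetilde M_3\le\kappa',\quad r\deg\widetilde M_3'\le2\kappa'.$$
*If $n=3j+1$, then $\deg\widetilde M_2=2\kappa_j$.*

*Proof.* The matrix $Y=X^{-1}$ satisfies $Y^{(q)}=YT(t)$. Hence
$$Y=Y^{(q^{-k})}W_k,\qquad W_k=T(t^{1/q^k})\cdots T(t^{1/q}).$$
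The degrees of $Y^{(q^{-k})}$ and of its inverse tend to $0$. Therefore
$$\deg\widetilde M=\lim_{k\to\infty}\deg(W_kMW_k^{-1}).$$

To compute $W_kMW_k^{-1}$, conjugate $M$ successively by $N(y_1),P(x_1),\ldots,N(y_k),P(x_k)$. Then substitute $y_j=zt^{2r/q^j}$ and $x_j=t^{1/q^j}$. The monomial $\prod y_j^{\nu_j}x_j^{\mu_j}$ becomes $z^{\sum\nu_j}t^{D(\nu,\mu)}$, where $\nu_j=\mu_j=0$ for $j>k$.

Let $n_j$ and $m_j$ be the partial sums of $\nu$ and $\mu$, with $m_0=0$. Then
$$D(\nu,\mu)=(1-1/q)\sum_{j\ge1}(2rn_j+m_j)q^{-j}$$
is strictly increasing in each partial sum.

Suppose that $M$ has weight $c$ and that our monomial has a nonzero coefficient. Then the coefficients extracted at the intermediate stages are nonzero too. They have weights $c+2m_{j-1}-3n_j$ and $c+2m_j-3n_j$.

A nonzero homogeneous operator on $V$ has weight in $[-6,6]$. For $M_1,M_2,M_3$ all coefficients lie in the span of the $a\wedge b$, where the weights lie in $[-5,5]$. Taking $h=5$ for these three operators and $h=6$ for the other two, we get
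$$n_j\le\Big\lfloor{h+c+2m_{j-1}\over3}\Big\rfloor,\qquad m_j\le\Big\lfloor{h-c+3n_j\over2}\Big\rfloor. \tag{7}$$
Lemma (1.1) gives better starting values:

- $n_1\le1$ for $M_1$, and $n_1\le2$ for $M_1'$;
- $n_1=0$ and $m_1\le3$ for $M_3$.

By induction, the partial sums of $\nu$ and $\mu$ are at most the partial sums of the following sequences.

| $M$ | $\nu$ | $\mu$ |
|---|---|---|
| $M_2$ | $3,3,3,3,\ldots$ | $5,4,5,4,\ldots$ |
| $M_1$ | $1,3,3,3,\ldots$ | $3,4,5,4,5,4,\ldots$ |
| $M_3$ | $0,2,3,3,\ldots$ | $3,4,4,5,4,5,4,\ldots$ |
| $M_1'$ | $2,4,4,4,\ldots$ | $4,6,6,6,\ldots$ |
| $M_3'$ | $0,4,4,4,\ldots$ | $6,6,6,6,\ldots$ |

The rows become periodic because (7) is unchanged when $2$ is added to all $n_j$ and $3$ to all $m_j$.

Let $D_1$ and $D_3$ be the values of $D$ on the rows of $M_1$ and $M_3$. Each primed row is termwise at most twice the corresponding unprimed row. So the four inequalities hold with $\kappa'=\max(D_1,rD_3)$.

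Put $\rho=6r+4+2\kappa$, so that $6r+4<\rho<6r+8$. The table gives
$$2\kappa={6r+5\over q}+{\rho\over q^2},\qquad D_1={2r+3\over q}+{\rho\over q^2},\qquad D_3={3\over q}+{4r+4\over q^2}+{\rho\over q^3}.$$
Using $q=2r^2$ and $r\ge2$ we find
$$2q^2(\kappa-D_1)=(2r-1)q-\rho>12r-(6r+8)>0,$$
$$2q^2(\kappa-rD_3)=q-8r+(1-1/r)\rho>(2r-1)(r-2)\ge0 .$$
Thus $\kappa'<\kappa$.

Now take $M=M_2$, $n=3j+1$ and $k\ge j$. A monomial that survives modulo $z^n$ has $n_i\le3\min(i,j)$ for all $i$. By (7) its partial sums are then bounded by those of the first row cut off after $j$ terms.

The monomial of this truncated row does occur. Indeed, extracting in turn the coefficients of $y^3,x^5,y^3,x^4$ gives the cycle
$$v_3\wedge v_1\ \mapsto\ v_{-3}\wedge v_{-2}\ \mapsto\ v_3\wedge v_2\ \mapsto\ v_{-3}\wedge v_{-1}\ \mapsto\ v_3\wedge v_1 .$$
It contributes $z^{3j}t^{2\kappa_j}$ times a nonzero operator, and every other surviving monomial has smaller degree. $\square$

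## §3 The ramification at infinity

Let $L=\mathbf F((\pi))$ be the completion of $\mathbf F(C_n)$ at the point above $\infty$. Let $u_n$ be the largest break of $L/\mathbf F((1/t))$ in the upper numbering. The next lemma is the form of Fontaine's criterion that we need.

**(3.1) Lemma.** *Let $E$ be a finite extension of $L$ with value group $\eta\mathbf Z$, where $\eta>0$. Let $\epsilon\in E$ with $v(\epsilon)>0$.*

1. *If $v(\epsilon)>u_n-1$, then $C_n$ has an $E$-rational point above $t+\epsilon$.*
2. *If $v(\epsilon)=u_n-1-\eta$, then it has none.*

*Proof.* Write $1/t=\phi(\pi)$ with $\phi\in\mathbf F[[Z]]$ of order $|G_n|$. The points in question correspond to the $\zeta$ in the maximal ideal $\mathfrak m_E$ with $\phi(\zeta)=1/(t+\epsilon)$. Note that $1/(t+\epsilon)-1/t$ has valuation $v(\epsilon)+2$.

By Weierstrass preparation, $\phi(Z)-\phi(\pi)$ is a unit of $\mathcal O_L[[Z]]$ times $\prod_{\sigma\in G_n}(Z-\sigma\pi)$. Hence
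$$v(\phi(\zeta)-\phi(\pi))=H\big(\max_\sigma v(\zeta-\sigma\pi)\big),\qquad H(x)=\sum_\sigma\min\big(x,v(\sigma\pi-\pi)\big).$$
Let $x_0=\max_{\sigma\ne1}v(\sigma\pi-\pi)$. The formula for the Herbrand function [S, IV §3, Lemma 3] gives $H(x_0)=u_n+1$.

The function $H$ is increasing and has slope at least $2$ to the left of $x_0\in\eta\mathbf Z$. So it does not take the value $H(x_0)-\eta$ on $\eta\mathbf Z$. This proves the second statement.

For the first, choose $\lambda\in L$ with $v(\lambda)=x_0$. The factorization shows that
$$\phi(\pi+\lambda Z)-\phi(\pi)=c\,(Z+c_2Z^2+\cdots)$$
with $v(c)=H(x_0)$ and $c_i\in\mathcal O_L$. This series maps $\mathfrak m_E$ onto $c\,\mathfrak m_E$. $\square$

**(3.2) Theorem.** *If $n=3j+1$ and $\kappa_j>\kappa'$, then $u_n=1+\kappa_j$.*

*Proof.* Take $E$ and $\epsilon$ as in the lemma, with $v(\epsilon)>\kappa'$. By Lemma (1.1),
$$T(t+\epsilon)=P(\epsilon)\,T(t)\,N(z\epsilon^{2r}).$$
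So $XZ$ is a matrix solution of (5) at $t+\epsilon$ if and only if $Z=BZ^{(q)}$, where
$$B=\big(1+\epsilon\widetilde M_1+\epsilon^2\widetilde M_1'\big)\big(1+\epsilon^2\widetilde M_2\big)\big(1+z\epsilon^{2r}\widetilde M_3^{(q)}+z^2\epsilon^{4r}(\widetilde M_3')^{(q)}\big).$$
This matrix is unitriangular over $E$. By Proposition (2.1) and $q=2r^2$, its two outer factors are congruent to $1$ modulo $\mathfrak m_E$.

*Suppose $v(\epsilon)>\kappa_j$.* Then $B\equiv1$ modulo $\mathfrak m_E$, and $Z=BB^{(q)}B^{(q^2)}\cdots$ converges to an invertible solution over $E$. By $(*)$ there is an $E$-rational point above $t+\epsilon$.

*Suppose $v(\epsilon)=\kappa_j-\eta$.* Then $\deg B=2\eta$. Choose an entry $B_{ab}$ of positive degree as close to the diagonal as possible, and let $Z$ be a unitriangular solution. By induction on the distance to the diagonal, the entries of $Z$ closer to the diagonal than $Z_{ab}$ are integral. Hence $Z_{ab}^q+Z_{ab}+B_{ab}$ is integral, and
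$$q\deg Z_{ab}=\deg B_{ab}\in\{\eta,2\eta\}.$$
As $q>2$, this gives $Z_{ab}\notin E$. By $(*)$ there is no $E$-rational point above $t+\epsilon$.

Now take $E=L(\pi^{1/k})$ with $k$ large and so divisible that $u_n,\kappa_j\in\eta\mathbf Z$. If $u_n-1>\kappa_j$, the choice $v(\epsilon)=u_n-1-\eta$ contradicts the second statement of Lemma (3.1). If $u_n-1<\kappa_j$, the choice $v(\epsilon)=\kappa_j-\eta$ contradicts the first. $\square$

## §4 The limit of the tower

**(4.1) Theorem.** *We have $|G_n|\to\infty$ and $(2g(C_n)-2)/|G_n|\to\kappa$.*

*Proof.* Write Hilbert's formula for the different in the upper numbering. The Hurwitz formula then reads
$${2g(C_n)-2\over|G_n|}=-2+\int_{-1}^\infty\Big(1-{1\over|G_n^x|}\Big)dx .$$
The upper numbering is compatible with quotients [S, IV §3]. So Theorem (3.2) shows that $G_n^x=1$ for all $n$ when $x\ge1+\kappa$.

It also shows that $1+\kappa_j$ is a break of $G_n$ whenever $\kappa_j>\kappa'$ and $3j+1\le n$. For fixed $x<1+\kappa$ the number of these breaks above $x$ tends to infinity with $n$. Hence $|G_n^x|\to\infty$, and the integral tends to $2+\kappa$. $\square$

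*Proof of Theorem A.* Proposition (1.2) and Theorem (4.1) give $\ell(C_\bullet)=2/\kappa$, which is the stated value. To compare it with (3), we use (6):
$$\kappa<{6r+5\over4r^2-2}<{3r-2\over(r-1)(2r-1)}={1\over r-1}+{1\over2r-1}.$$
After clearing denominators, the middle inequality becomes $3r>1$. $\square$

## §5 Ramification and splitting in a recursive tower

From now on $q$ is any power of a prime $p$. We let $C_\bullet$ be a recursive tower over $\mathbf F_q$ with limit $\ell>0$, defined by $\pi_1,\pi_2:\Gamma\to C$.

Forgetting the last or the first factor gives two maps $C_{n+1}\to C_n$, of degrees $\deg\pi_1$ and $\deg\pi_2$. So the genus grows at least like the $n$-th power of the larger degree. The number of points grows at most like the $n$-th power of the smaller one. Hence both degrees equal some $d\ge2$; compare [G-S2].

The monotone limits
$$\gamma=\lim_{n\to\infty}{2g(C_n)-2\over d^n},\qquad \nu=\lim_{n\to\infty}{\#C_n(\mathbf F_q)\over d^n}$$
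are finite and positive, and $\ell=2\nu/\gamma$.

It is convenient to extend the tower in both directions. For $i\le j$ let $C_{[i,j]}$ be a copy of $C_{j-i}$ whose projections to $C$ are numbered $i,\ldots,j$. Unless we say otherwise, it covers $C$ through the projection numbered $0$. For a geometric point $R$ of $\Gamma$ let $e_i(R)$ and $d_i(R)$ be the ramification index and different exponent of $\pi_i$.

**(5.1) Proposition.** *There are finitely supported, Galois invariant functions $\delta,\sigma:C(\overline{\mathbf F}_q)\to\mathbf R_{\ge0}$ with*
$$2g(C)-2+\sum_P\delta(P)=\gamma,\qquad \sum_P\sigma(P)=\nu,$$
*such that at every geometric point $R$ of $\Gamma$*
$$e_1\delta(\pi_1R)-d_1=e_2\delta(\pi_2R)-d_2,\qquad e_1\sigma(\pi_1R)=e_2\sigma(\pi_2R). \tag{8}$$

*Proof.* Let $Z\to C$ be a separable cover of degree $D$, and let $P$ be a geometric point of $C$. Choose a point $Q$ above $P$ at random, with probability $e(Q|P)/D$. Put
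$$\alpha={d(Q|P)\over e(Q|P)},\qquad \beta=\begin{cases}1/e(Q|P)&\text{if $Q$ is $\mathbf F_q$-rational,}\\ 0&\text{otherwise.}\end{cases}$$
These probability distributions are compatible with passage to a further cover. Under such a passage $\alpha$ can only increase and $\beta$ can only decrease. Writing $\mathbf E_P$ for expectation, we have
$$\sum_P\mathbf E_P\alpha={2g(Z)-2\over D}-(2g(C)-2),\qquad \sum_P\mathbf E_P\beta={\#Z(\mathbf F_q)\over D}. \tag{9}$$

Take a random point of $C_{[-n,n]}$ above $P$, with images $Q^-$ on $C_{[-n,0]}$ and $Q^+$ on $C_{[0,n]}$. These two images are independent. Indeed, $C_{[-n,n]}$ is the normalized fibre product over $C$. So the ramification indices over $P$ of the points above a given pair add up to $e(Q^-|P)e(Q^+|P)$.

Let $\alpha_n,\alpha_n^-,\alpha_n^+$ be the values of $\alpha$ at the three points. We have $\alpha_n\ge\alpha_n^\pm$. By (9) the three sums of expectations have the same finite limit. Therefore $\mathbf E_P(\alpha_n-\alpha_n^\pm)\to0$. By independence,
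$$\mathbf E_P|\alpha_n^+-\mathbf E_P\alpha_n^-|\le\mathbf E_P|\alpha_n^+-\alpha_n^-|\longrightarrow0 .$$
So $\alpha_n$ and $\alpha_n^\pm$ converge in mean to the *constant* $\delta(P)=\lim\mathbf E_P\alpha_n$.

The same argument with $\beta_n\le\beta_n^\pm$ shows that these variables converge in mean to a constant $\sigma(P)$. The formulas for the two sums follow from (9) by monotone convergence.

Next fix $R$ on $\Gamma=C_{[0,1]}$. Choose $Q$ on $C_{[-n,n+1]}$ above $R$ with probability proportional to $e(Q|R)$. We can regard this curve as a cover of $C$ through either of the projections $0$ and $1$. In both cases our distribution is the previous one conditioned on an event of probability at least $1/d$.

For $i=1,2$ let $\alpha^{(i)},\beta^{(i)}$ be the resulting variables over $\pi_iR$. By monotonicity they converge in mean to $\delta(\pi_iR)$ and $\sigma(\pi_iR)$. The quantities
$$e_i\alpha^{(i)}-d_i={d(Q|R)\over e(Q|R)}\qquad\text{and}\qquad e_i\beta^{(i)}$$
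do not depend on $i$. This gives (8).

The function $\sigma$ is supported on $C(\mathbf F_q)$. If $\delta(P)>0$, then some chain $(R_1,R_2,\ldots)$ with $\pi_1R_1=P$ contains a ramification point of $\pi_1$ or $\pi_2$. For the first such point $R$, relation (8) gives $\delta(P)=\delta(\pi_1R)$. So $\delta$ takes only finitely many positive values. Being summable, it has finite support. $\square$

Let $S$ be the support of $\sigma$. It is nonempty, and $\pi_1^{-1}S=\pi_2^{-1}S$ by (8). Write $K_P$ for the completion of $\mathbf F_q(C)$ at $P$.

**(5.2) Proposition.** *For each $P\in S$ there is a finite, totally ramified Galois extension $L_P/K_P$, of degree $e_P$ and different exponent $d_P$, with*
$$\sigma(P)=1/e_P,\qquad \delta(P)=d_P/e_P.$$
*Every point $R\in\pi_1^{-1}S$ is rational. The completion of $\mathbf F_q(\Gamma)$ at $R$ has an extension which, for both $i=1$ and $i=2$, is isomorphic to $L_{\pi_iR}$ over $K_{\pi_iR}$.*

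*Proof.* The variables $\beta_n$ take values in $\{0,1,1/2,1/3,\ldots\}$. So $\sigma(P)=1/e_P$ for an integer $e_P$.

Since $\beta$ can only decrease, every point above $P$ on any $C_{[i,j]}$ with $i\le0\le j$ has $\beta\ge1/e_P$. That is, it is rational and its ramification index is at most $e_P$. Call the point *full* if its index equals $e_P$. On $C_{[0,n]}$, $C_{[-n,0]}$ and $C_{[-n,n]}$ a random point is full with probability tending to $1$.

Let $L^+$ and $L^-$ be the completions at full points of some $C_{[0,n]}$ and some $C_{[-n',0]}$. The factors of $L^-\otimes_{K_P}L^+$ are completions at points of $C_{[-n',n]}$, so all of them have degree $e_P$. Hence $L^+$ and $L^-$ are isomorphic and Galois over $K_P$. The two choices were arbitrary, so this defines $L_P$.

Any full point lies below a point whose image on some $C_{[0,n]}$ is full. Its completion is therefore also $L_P$. It follows that $\delta(P)=d_P/e_P$.

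Finally, for large $n$ some point of $C_{[-n,n+1]}$ above $R$ is full for both projections $0$ and $1$. Its completion is the required extension. $\square$

## §6 The possible limits of recursive towers

Put
$$s=1+\gamma/\nu=1+2/\ell .$$
By a *differential of weight $a$* we mean a rational section, defined over $\mathbf F_q$, of the $a$-th power of the canonical bundle. A function or differential $\phi$ on $C$ is *invariant* if $\pi_1^*\phi=\pi_2^*\phi$.

**(6.1) Lemma.** *Every invariant function is constant.*

*Proof.* Suppose that $f$ is invariant and nonconstant. Then $\mathbf F_q(C_n)$ is generated by $n$ conjugates of $\mathbf F_q(\Gamma)$ over $\mathbf F_q(f)$. So its degree over $\mathbf F_q(f)$ is bounded in $n$. This contradicts $d\ge2$. $\square$

The construction in the next lemma is used for étale correspondences in [K].

**(6.2) Lemma.** *There is a nonzero invariant differential $\omega$, of weight $k\ge1$ prime to $p$, such that*
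$$\operatorname{ord}_x\big(\omega/(dx/x)^k\big)=ks$$
*for every $P\in S$ and every uniformizer $x$ of $L_P$.*

*Proof.* Consider the Galois invariant real functions $\delta'$, supported in $\operatorname{supp}\delta\cup S$, that agree with $\delta$ on $S$ and satisfy the first relation in (8). They form an affine space containing $\delta$. By Proposition (5.2) this space is defined over $\mathbf Q$.

For a rational element $\delta'$ put $\gamma'=2g(C)-2+\sum\delta'(P)$. The group $\operatorname{Pic}^0(C)(\mathbf F_q)$ is finite, so there is a differential $\omega$ of some weight $k\ge1$ with divisor
$$k\sum_P\big((\gamma'/\nu)\sigma(P)-\delta'(P)\big)P .$$
By (8) the differentials $\pi_1^*\omega$ and $\pi_2^*\omega$ have the same divisor. After raising to the power $q-1$ we may assume that $\omega$ is invariant. By Proposition (5.2), the order of $\omega/(dx)^k$ in $L_P$ is $k\gamma'/\nu$.

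By Lemma (6.1), nonzero invariant differentials of the same weight are proportional. Hence $\gamma'$ does not depend on $\delta'$. The rational $\delta'$ are dense, so $\gamma'=\gamma$. This gives the stated order.

Suppose that $p$ divides $k$, and write $\omega=f\,(dy)^k$. Then $df/f$ does not depend on the choice of $y$ and is invariant. If it is nonzero, its $k$-th power is proportional to $\omega$, and we use it in place of $\omega$. If it is zero, we replace $\omega$ by its $p$-th root and repeat. $\square$

At a rational point, the $(q-1)$-th power of a uniformizer has a canonical leading term. The next proposition compares this term with $\omega$.

**(6.3) Proposition.** *Put $h=1$ if $p$ divides the integer $k(s+1)$, and $h=2$ otherwise. Then the group $\mathbf Z(q-1)+\mathbf Zs$ does not meet the open interval $(0,h)$.*

*Proof.* Suppose that $\theta=b(q-1)-as$ lies in $(0,h)$, with $a,b\in\mathbf Z$. We shall construct a nonconstant invariant function.

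*Admissible uniformizers.* If $h=1$, call every uniformizer of $L_P$ admissible. If $h=2$, write
$$\omega=c_0x^{ks}(1+c_1x+\cdots)(dx/x)^k$$
and call $x$ admissible if $c_1=0$. The substitution $x=\lambda x'(1+\mu x'+\cdots)$ changes $c_1$ into $\lambda c_1+k(s+1)\mu$.

So in both cases admissible uniformizers exist, and any two of them satisfy $x'=\lambda x(1+O(x^h))$ with $\lambda\in\mathbf F_q^*$. Consequently
$$x'^{\,q-1}=x^{q-1}(1+O(x^h)),\qquad dx'/x'=(1+O(x^h))\,dx/x. \tag{10}$$
The notion depends only on the field $L_P$ and on $\omega$. In particular it is preserved by $\operatorname{Gal}(L_P/K_P)$.

*A Frobenius operator.* For a differential $\phi$ of weight $-a$, the product $\phi^k\omega^a$ is a function. At any place put
$$\operatorname{ord}^*\phi=\operatorname{ord}(\phi^k\omega^a)/k,$$
and call $\phi$ *regular* there if $\operatorname{ord}^*\phi\ge0$. The regular differentials of weight $-a$ form a line bundle $\mathcal L$ on $C$. The same definitions apply on $\Gamma$ and over the local fields.

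Choose a power $q'>1$ of $q$ with $q'\equiv1\bmod k$, and put
$$\Phi(\phi)=\phi^{q'}\omega^{a(q'-1)/k}.$$
This operator is additive, preserves the weight $-a$, multiplies $\operatorname{ord}^*$ by $q'$, and commutes with $\pi_1^*$ and $\pi_2^*$.

*An invariant system of principal parts.* For an admissible uniformizer $x$ of $L_P$ put
$$\xi_x=x^{-b(q-1)}(dx/x)^{-a}.$$
Then $\operatorname{ord}^*\xi_x=-\theta<0$. If $x'$ is also admissible, (10) gives
$$\operatorname{ord}^*(\Phi^n\xi_x-\Phi^n\xi_{x'})\ge q'^{\,n}(h-\theta),$$
and this tends to infinity with $n$.

Choose $\lambda_P\in L_P$ of trace $1$ over $K_P$. For one sufficiently large $n$ and all $P\in S$, the differential
$$\xi_P=\operatorname{Tr}_{L_P/K_P}(\lambda_P\Phi^n\xi_x)$$
is defined over $K_P$ and differs by a regular differential from $\Phi^n\xi_{x'}$, for every admissible $x'$. Put $\xi_P=0$ for $P\notin S$. Then $\xi=(\xi_P)$ is a system of principal parts for $\mathcal L$ with a pole at each point of $S$.

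The systems $\pi_1^*\xi$ and $\pi_2^*\xi$ have the same principal parts. Away from $\pi_1^{-1}S$ this is clear. At a point of $\pi_1^{-1}S$ we pass to the common extension given by Proposition (5.2). There both agree with $\Phi^n\xi_x$ up to a regular differential.

*An invariant function.* The quotient of the systems of principal parts by those of global rational sections is the finite group $H^1(C,\mathcal L)$, and $\Phi$ acts on it. So for some $i>j$ the system $(\Phi^i-\Phi^j)\xi$ comes from a global differential $\phi$ of weight $-a$. It has a pole, because the poles of $\Phi^i\xi$ are of higher order than those of $\Phi^j\xi$.

The difference $\psi=\pi_1^*\phi-\pi_2^*\phi$ is regular on all of $\Gamma$. The everywhere regular differentials of weight $-a$ on $\Gamma$ form a finite set stable under $\Phi$. Hence $\Phi^{i'}\psi=\Phi^{j'}\psi$ for some $i'>j'$.

Then $\phi'=(\Phi^{i'}-\Phi^{j'})\phi$ is invariant and still has a pole. So $\phi'^{\,k}\omega^a$ is a nonconstant invariant function, contrary to Lemma (6.1). $\square$

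*Proof of Theorem B.* Let $q=8$ and suppose $\ell>3/2$. By (1) we have $\ell<2$, so $2<s<7/3$. Then $7-3s$ lies in $(0,1)$, which Proposition (6.3) forbids.

Now let $q$ be arbitrary and $\ell>2$, so that $1<s<2$. By Proposition (6.3) the group $\mathbf Z(q-1)+\mathbf Zs$ is cyclic with a generator at least $1$. Since $s<2$, this generator is $s$. Hence $q-1=as$ for a positive integer $a$.

The group meets $(0,2)$, so $p$ divides $k(s+1)$. Therefore $p$ divides $ak(s+1)=k(q-1+a)$, which gives $a\equiv1\bmod p$. Thus $\tau=q+1-a$ is divisible by $p$, and
$$\ell={2\over s-1}={2(q+1-\tau)\over\tau-2}.$$
Finally, the inequality $\ell\le\sqrt q-1$ is equivalent to $\tau\ge2\sqrt q$. $\square$

For $q=27,32,128$ the smallest admissible values of $\tau$ are $12,12,24$. They give $16/5$, $21/5$ and $105/11$, which are the values of (3). For $q=p$ the condition $\tau\ge p$ is incompatible with $\ell>2$. This proves the consequences stated in the introduction.
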